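\documentclass[11pt]{amsart}
\usepackage{amssymb, hyperref}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cT{\mathcal{T}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}
\title[Quasiradial multipliers of convex bodies]{Endpoint bounds for quasiradial Fourier multipliers of arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a$ be the Minkowski functional of a convex body in $\R^d$, with no assumption of smoothness or curvature. We prove a multiplier theorem of sharp order for $m(a(\zeta))$ when $\frac1{d+2}\le|\frac1p-\frac12|<\frac1{d-1}$. This range goes beyond the Stein--Tomas exponent. In its interior we also obtain endpoint estimates and bounds for the associated maximal operators. In particular, the Bochner--Riesz means of every convex body in $\R^3$ obey the sharp Euclidean bounds for $10/3\le p<\infty$. In high dimensions some upper restriction on $|\frac1p-\frac12|$ is necessary.
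\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^d$, $d\ge2$, be a convex body with $B(0,1/A)\subset\Omega\subset B(0,A)$, and let $a(\zeta)=\inf\{t>0:\zeta\in t\Omega\}$. For a function $m$ on $(0,\infty)$ we study the operators
$$\wh{T_mf}(\zeta)=m(a(\zeta))\wh f(\zeta),\qquad M_mf=\sup_{t>0}|T_{m(\cdot/t)}f|.$$
The basic examples are the Riesz means $R^\lambda_t$, with multipliers $(1-a(\zeta)/t)_+^\lambda$. We write
$$\kappa(p)=\Big|\frac1p-\frac12\Big|,\qquad \lambda(p)=d\kappa(p)-\frac12 .$$

For the Euclidean ball, $R^\lambda_1$ can be bounded on $L^p$ only if $\lambda>\lambda(p)$. The Bochner--Riesz conjecture says that this suffices when $\lambda>0$. It was proved in the plane by Carleson and Sj\"olin \cite{CS}. For $\kappa(p)\ge\frac1{d+1}$ it follows from the Stein--Tomas theorem by Fefferman's argument \cite{Fef}. Lee \cite{Lee} reached $\kappa(p)\ge\frac1{d+2}$, and Lee, Rogers and Seeger \cite{LRS} proved the corresponding endpoint square function estimates. The range has been enlarged several times since \cite{BG}. Recently OpenAI announced a proof of the conjecture in three dimensions \cite{OAI}, and of the stronger local smoothing conjecture in all dimensions (see the account in \cite{Wang}). We do not use these announcements.

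Heo, Nazarov and Seeger \cite{HNS} characterized radial multipliers for $d\geq4$ and $\kappa(p)>\frac1{d-1}$. Kim \cite{Kim} extended their theorem to smooth distance functions $a$ whose level sets have nonvanishing Gaussian curvature. He asked what happens without the curvature assumption, noted that his argument does not seem to give endpoint results in that case, and pointed to general convex domains.

In the plane much is known about such domains. Following work of Sj\"olin \cite{Sj} on smooth curves, Seeger and Ziesler \cite{SZ} showed that the Riesz means of every convex domain are bounded for $\lambda>\max(\lambda(p),0)$. Cladek \cite{Cl1,Cl2} treated more general multipliers and square functions, and Roy \cite{Roy} proved a uniform decoupling inequality for convex curves. For $d\ge3$ we know of no sharp result in the literature that covers all convex bodies. The surface measure of $\partial\Omega$ need not satisfy any nontrivial restriction estimate, and the nearly flat pieces of $\partial\Omega$ can have very different shapes.

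Our results hold for every convex body in every dimension. Fix a nontrivial $\chi\in C_c^\infty(0,\infty)$, and let $H^\alpha$ be the $L^2$ Sobolev space on $\R$.

\begin{thm}\label{thm:A}
Let $d\ge2$, $1<p<\infty$, $\frac1{d+2}\le\kappa(p)<\frac1{d-1}$, and $\alpha>d\kappa(p)$. Then
$$\|T_m\|_{L^p\to L^p}\les\sup_{t>0}\|\chi\, m(t\cdot)\|_{H^\alpha}.$$
\end{thm}

When $m$ has compact support in $(0,\infty)$ we reach the critical smoothness, and we also bound the maximal operator. Below, $B^\alpha_{2,r}$ is the Besov space on $\R$.

\begin{thm}\label{thm:B}
Let $d\ge2$, $2<q<\infty$, and $\frac1{d+2}<\kappa(q)<\frac1{d-1}$. If $m$ is supported in $[1/2,2]$, then
$$\|M_m\|_{L^q\to L^q}\les\|m\|_{B^{d\kappa(q)}_{2,1}},\qquad
\|M_m\|_{L^{q,1}\to L^{q,\infty}}\les\|m\|_{B^{d\kappa(q)}_{2,\infty}}.$$
The same bounds hold for $T_m$, at both $q$ and $q'$.
\end{thm}

\begin{cor}\label{cor}
Let $1<p<\infty$ and $\frac1{d+2}\le\kappa(p)<\frac1{d-1}$.
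\begin{enumerate}[(i)]
\item If $\lambda>\lambda(p)$, then $R_1^\lambda$ is bounded on $L^p$.
\item If $\kappa(p)>\frac1{d+2}$, then $R_1^{\lambda(p)}$ maps $L^{p,1}$ to $L^{p,\infty}$.
\item If $\kappa(p)>\frac1{d+2}$ and $p>2$, then the conclusions of (i) and (ii) also hold for $\sup_t|R^\lambda_tf|$. In particular, $R^\lambda_tf\to f$ almost everywhere as $t\to\infty$, for $f\in L^p$ and $\lambda>\lambda(p)$.
\end{enumerate}
\end{cor}

The constants depend on $\Omega$ only through $A$. For symmetric bodies they are therefore independent of $\Omega$, by John's theorem. The ball shows that the orders $d\kappa(p)$ and $\lambda(p)$ cannot be lowered.

The condition $\kappa(p)<\frac1{d-1}$ is vacuous for $d\le3$. In high dimensions some condition of this kind is needed. If $\Omega$ is a circular cylinder and $\kappa(p)\ge\frac3{2(d-1)}$, then $T_m$ is unbounded on $L^p$ for every nonzero $m\in C_c^\infty(0,\infty)$; see Section \ref{sec:cyl}. Thus the sufficient condition of \cite{Kim} does not extend to all convex bodies in its full range.

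We do not reach the conjectured range $\kappa(p)>\frac1{2d}$ when $d\ge3$, and we leave open the interval $\frac1{d-1}\le\kappa(p)<\frac3{2(d-1)}$. For the ball, better Lorentz and Besov indices are known at the endpoint \cite{LRS}.

The proof follows the multilinear method of Bourgain and Guth \cite{BG}, which Lee \cite{Lee2} applied to square functions, together with the iteration of Bourgain and Demeter \cite{BD}. Our caps are a graph version of Macbeath regions; see \cite{ELR,AFM}. The right-hand side of our model inequality is suggested by the wave envelopes of \cite{GWZ} and the wave packet density of \cite{GHLW}. Three points need separate arguments for a general convex body.
\begin{itemize}
\item Caps whose normals lie near a hyperplane may sit along an edge. They are controlled by tilting the direction of projection (Lemma \ref{lem:narrow}).
\item A cap of depth $h$ may be much narrower than $h^{1/2}$. The resulting loss of orthogonality is paid for by a counting inequality (Lemma \ref{lem:count}).
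\item There is no Fourier decay to use at the endpoint. However, all but a small number of caps lie close to a uniformly convex graph (Lemma \ref{lem:flat}), and to these we can apply Tao's sparse covering argument \cite{Tao}.
\end{itemize}

\subsection*{Structure of the paper}
Section \ref{sec:model} proves a model inequality, assuming a decoupling lemma. That lemma is proved in Section \ref{sec:dec}. Section \ref{sec:B} derives a square function estimate and Theorem \ref{thm:B}. Section \ref{sec:A} contains the proofs of Theorem \ref{thm:A} and Corollary \ref{cor}, and the example of the cylinder.

\subsection*{Notation}
Throughout, $n=d-1$ and $\zeta=(\xi,z)\in\R^n\times\R$. The spectrum of a function is the support of its Fourier transform. The polar of a convex set $U$ is $U^\circ$. Two symmetric convex sets are comparable if each lies in a bounded dilate of the other. Implicit constants may depend on $d$, $A$, the exponents, $\epsilon$ and fixed cutoff functions. They never depend on the convex function $\phi$ below.

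\section{A model inequality}\label{sec:model}

\subsection{Caps}
Let $\cC_n$ be the class of convex $1$-Lipschitz functions on $\R^n$. For $\phi\in\cC_n$ and $0<h\le1$, put
\begin{gather*}
\Delta_\eta\phi(\xi)=\phi(\xi+\eta)+\phi(\xi-\eta)-2\phi(\xi),\qquad
W_h(\xi)=\{\eta:|\eta|\le1,\ \Delta_\eta\phi(\xi)\le h\},\\
\cN_h=\{(\xi,z):|\xi|\le1,\ |z-\phi(\xi)|\le h\}.
\end{gather*}
The set $W_h(\xi)$ is a symmetric convex body.

\begin{lem}\label{lem:W}
Let $W=W_h(\xi)$ and $v\in\partial\phi(\xi)$.
\begin{enumerate}[(i)]
\item $B(0,h/2)\subset W\subset W_{h'}(\xi)\subset(h'/h)W$ for $h\le h'\le1$.
\item $0\le\phi(\xi+\eta)-\phi(\xi)-v\cdot\eta\le h$ for $\eta\in W$.
\item If $\xi'\in\xi+\frac12W$ and $v'\in\partial\phi(\xi')$, then $|(v'-v)\cdot\eta|\le2h$ for $\eta\in W$.
\item If $\xi'\in\xi+\frac18W$, then $\frac13W\subset W_h(\xi')\subset3W$.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (i) and (ii) follow from convexity and the Lipschitz bound. For (iii), apply (ii) at the points $\xi'\pm\eta/2$. If $\xi'\in\xi+tW$ and $\eta\in(1-t)W$, then (ii) gives $\Delta_\eta\phi(\xi')\le2h$. Hence $\frac{1-t}2W\subset W_h(\xi')$. Use this with $t=1/8$, and then with the two points exchanged and $t=2/7$, to get (iv).
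\end{proof}

Let $c_0=(200n)^{-1}$ and $c_1=c_0/(20\sqrt n)$. Choose a maximal set of points $\xi_\theta\in\R^n$ for which the sets $\xi_\theta+c_1W_\theta$ are disjoint, where $W_\theta=W_h(\xi_\theta)$. The \emph{caps of depth $h$} are the sets $\theta=\xi_\theta+c_0W_\theta$. We denote their collection by $\Theta_h$, and we write $k\theta=\xi_\theta+kc_0W_\theta$. For each cap fix $v_\theta\in\partial\phi(\xi_\theta)$ and put
$$\ell_\theta(\xi)=\phi(\xi_\theta)+v_\theta\cdot(\xi-\xi_\theta),\qquad
\Pi_\theta=\{(\eta,z):\eta\in W_\theta,\ |z-v_\theta\cdot\eta|\le h\}.$$
Comparing volumes gives the following \emph{packing principle}. If $U$ is a symmetric convex body, then only $O_C(1)$ caps $\theta\in\Theta_h$ have $W_\theta\supset C^{-1}U$ and center in a given translate of $CU$.

By Lemma \ref{lem:W}(iv), each set $10\theta$ meets $O(1)$ of the others, and the sets $\xi_\theta+10c_1W_\theta$ cover $\R^n$. Using John ellipsoids we obtain a partition of unity $\{\psi_\theta\}$, with $\psi_\theta$ supported in $\theta$ and $|(\eta\cdot\nabla)^k\psi_\theta|\les_k1$ for $\eta\in W_\theta$. For $f$ on $\R^d$ let $f_\theta=\psi_\theta(D)f$, the multiplier acting in the variable $\xi$. Interpolation between $L^2$ and $L^\infty$ gives
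\begin{equation}\label{eq:analysis}
\sum_{\theta\in\Theta_h}\|f_\theta\|_q^q\les\|f\|_q^q,\qquad 2\le q<\infty.
\end{equation}
If $\delta\le h$, $\omega\in\Theta_\delta$, $\theta\in\Theta_h$, and $2\omega$ meets $2\theta$, then Lemma \ref{lem:W} gives
\begin{equation}\label{eq:nest}
\tfrac19W_\theta\subset W_h(\xi_\omega)\subset9W_\theta,\qquad
3\omega\subset\xi_\theta+\tfrac12W_\theta,\qquad 2\theta\subset\xi_\omega+W_h(\xi_\omega).
\end{equation}

\subsection{Statement of the inequality}
A \emph{$\delta$-family} is a finite sequence $u=(u_s)_{s\in S}$ of $L^2$ functions, with $S\subset[1,2]$, such that $u_s$ has spectrum in the dilate $s\cN_\delta$. We write
$$|u|=\Big(\sum_s|u_s|^2\Big)^{1/2},\qquad u_\theta=(\psi_\theta(D/s)u_s)_{s\in S}.$$
Modulating the components does not change $|u|$, so we may always assume $\phi(0)=0$.

For $\Lambda\ge1$, the family is \emph{$\Lambda$-curved} if there is a function $\wt\phi\le\phi$ on $B(0,4)$ such that $\wt\phi-|\xi|^2/\Lambda$ is convex and
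$$\phi(\xi)-\wt\phi(\xi)\le3\delta\quad\text{whenever $s(\xi,z)$ lies in the spectrum of $u_s$.}$$

Put
$$\beta=\frac{n(q-2)}2-1=q\lambda(q),\qquad\gamma_n(q)=\max\Big\{\frac{n(q-2)}4,\ \frac{nq}2-n-1\Big\}.$$
If $q>2(d+2)/d$, then $\varsigma:=(\beta-\gamma_{n-1}(q))/4$ is positive. For a symmetric convex body $U\subset\R^d$, let
$$\|u\|_{q,U}=\big\|(|u|^2*|U|^{-1}1_U)^{1/2}\big\|_q .$$
Comparable bodies give comparable norms. For dyadic $\delta$ and a $\delta$-family $u$, define
$$[u]=\sum_{\substack{\delta\le h\le1\\ h\text{ dyadic}}}h^{\varsigma}\sum_{\theta\in\Theta_h}\|u_\theta\|_{q,U_\theta}^q,\qquad U_\theta=\frac h\delta\,\Pi_\theta^\circ .$$

\begin{prop}\label{prop:model}
Let $2(d+2)/d<q<\infty$. There is $c>0$ such that, for every $\epsilon>0$, every $\Lambda$-curved $\delta$-family with $S\subset[1,1+c]$ satisfies
$$\|u\|_q^q\les\Lambda^\epsilon\delta^{-\beta}[u].$$
\end{prop}

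The proof uses the following decoupling inequality, with $n-1$ in place of $n$.

\begin{lem}\label{lem:dec}
Let $n\ge0$, $\phi\in\cC_n$, $2\le q<\infty$, $K\ge1$ and $\epsilon>0$. If $f\in L^2(\R^{n+1})$ has spectrum in $\{|\xi|\le K,\ |z-\phi(\xi)|\le K\delta\}$, then
$$\|f\|_q^q\les_K\delta^{-\gamma_n(q)-\epsilon}\sum_{\theta\in\Theta_\delta}\|f_\theta\|_q^q .$$
\end{lem}

For $n=0$ there is one cap and the lemma is trivial. In the rest of this section $n\ge1$, and we assume Lemma \ref{lem:dec} for $n-1$.

\subsection{Rescaling}\label{sec:resc}
Let $u$ be a $\delta$-family, let $h\geq\delta$ be dyadic, and let $\theta\in\Theta_h$ meet $B(0,1)$. Choose a linear map $L$ with $LB(0,10)\subset W_\theta\subset\sqrt n\,LB(0,10)$. The function
$$\phi^\theta(\xi)=h^{-1}(\phi-\ell_\theta)(\xi_\theta+L\xi)$$
has values in $[0,1]$ on $B(0,10)$, so it is $1$-Lipschitz on $B(0,9)$. We redefine it outside $B(0,9)$ so that $\phi^\theta\in\cC_n$. Consider the affine map
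$$(\xi,z)\mapsto\big(\xi_\theta+L\xi,\ \ell_\theta(\xi_\theta+L\xi)+hz\big).$$
The part of $\cN_\delta$ above $\theta$ lies in the image of $\cN_{\delta/h}(\phi^\theta)\cap\{|\xi|\le1/2\}$. Hence, after a modulation of each component and one linear change of variables, $u_\theta$ becomes a $(\delta/h)$-family $\wt u_\theta$ for $\phi^\theta$, with the same $S$. We suppress the Jacobian, which appears on both sides of each inequality. Since $|L\xi|\ges h|\xi|$, the family $\wt u_\theta$ is $(C\Lambda/h)$-curved if $u$ is $\Lambda$-curved.

For $\delta\le h'\le h$ and $|\xi|\le1$, Lemma \ref{lem:W} gives
$$LW^{\phi^\theta}_{h'/h}(\xi)=W_{h'}(\xi_\theta+L\xi)\cap LB(0,1)\supset(30\sqrt n)^{-1}W_{h'}(\xi_\theta+L\xi).$$
Let $\wt\omega$ be a cap of $\phi^\theta$ of depth $h'/h$ that meets $B(0,1/2)$, and view it in the original coordinates. By packing, it meets $O(1)$ caps $\omega\in\Theta_{h'}$. By Lemma \ref{lem:W}(iii), the boxes $\Pi_\omega$ and $\Pi_{\wt\omega}$ are comparable for each of them. Conversely, for each $\omega$ there are $O(1)$ pairs $(\theta,\wt\omega)$ with $\omega\cap\theta\cap\wt\omega\ne\emptyset$. The kernels of a cutoff $\psi(D/s)$ have an integrable majorant that is independent of $s$. Therefore
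\begin{equation}\label{eq:resc}
\sum_{\theta}\sum_{\wt\omega}\|(\wt u_\theta)_{\wt\omega}\|_q^q\les\sum_{\omega\in\Theta_{h'}}\|u_\omega\|_q^q,\qquad\qquad
\sum_{\theta}[\wt u_\theta]\les h^{-\varsigma}[u],
\end{equation}
with constants independent of $h$.

\subsection{Multilinear estimates}
Let $w(x)=(1+|x|^2)^{-5d}$, $w_r=r^{-d}w(\cdot/r)$, and $E_rg=(|g|^2*w_r)^{1/2}$. Then $\|E_rg\|_q\simeq\|g\|_{q,B(0,r)}$. We use three standard facts.
\begin{enumerate}[(E1)]
\item $E_rg(x)\les(1+|x-y|/r)^{5d}E_rg(y)$. For $r\le r'$ we have $E_rg\le(r'/r)^{d/2}E_{r'}g$ and $w_r*w_{r'}\les w_{r'}$.
\item If the multipliers $b_j$ have boundedly overlapping supports and $|\partial^\iota b_j|\les r^{|\iota|}$, then
$$\sum_jE_r(b_j(D)g)^2\les(E_rg)^2,\qquad E_r\Big(\sum_jb_j(D)g_j\Big)^2\les\sum_j(E_rg_j)^2 .$$
\item If the $1/r$-neighbourhood of the spectrum of each component of $g$ has measure at most $Kr^{-d}$, then $|g|\les K^{1/2}E_rg$. Thus a $\delta$-family satisfies $|u|\les E_1u$ and $|u|\les\delta^{-n/2}E_{1/\delta}u$.
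\end{enumerate}
For (E2), note that the maps $G\mapsto(b_jG)_j$ and $(G_j)\mapsto\sum b_jG_j$ are bounded on the Sobolev space $H^{5d}$ at scale $1/r$. By duality they are bounded on $H^{-5d}$. For (E3), multiply $g$ by a Schwartz function with spectrum in $B(0,1/r)$ and use Plancherel's theorem.

Fix parameters $0<\nu\le h/2$, where $h\leq1$. Call $g=(g_s)$ \emph{$(v,R)$-directed} if any two points in the spectrum of one component satisfy
$$|z-z'-v\cdot(\xi-\xi')|\le\nu|\xi-\xi'|+20/R .$$
Our examples arise as follows. Let $\delta\le1/R$, and let $\cT\subset\Theta_{1/R}$ consist of caps that meet some $\omega\in\Theta_\delta$ with $|v_\omega-v|\le\nu$. Suppose that $g_s$ has spectrum in
\begin{equation}\label{eq:dir}
s\bigcup_{\tau\in\cT}\{(\xi,z):\xi\in2\tau,\ |z-\phi(\xi)|\le4/R\}.
\end{equation}
Then $g$ is $(v,R)$-directed. Indeed, $\phi\ge\ell_\omega$ everywhere, and $\phi\le\ell_\omega+1/R$ on $2\tau$ by \eqref{eq:nest}. So any two points of the union satisfy $z-z'\le v_\omega\cdot(\xi-\xi')+9/R$, where $\omega$ belongs to the first point.

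Call $v_1,\dots,v_d\in B(0,2)$ \emph{transversal} if the vectors $N_i=(-v_i,1)$ satisfy $|\det(N_1,\dots,N_d)|\ge(h/2)^n$. The next lemma is a form of the Bennett--Carbery--Tao theorem \cite{BCT} that needs no smoothness. Its proof follows the scheme of \cite{Guth,Bej}.

\begin{lem}\label{lem:ml}
Let $\epsilon>0$, and let $\nu$ be small enough, depending on $\epsilon$ and $h$. If $v_1,\dots,v_d$ are transversal, $g_i$ is $(v_i,R)$-directed, and $1\le r\le R$, then
$$\avg_{B(x,R)}\prod_{i=1}^d(E_rg_i)^{2/n}\les_hR^\epsilon\prod_{i=1}^dE_Rg_i(x)^{2/n}.$$
\end{lem}
\begin{proof}
Let $r\le r'\le\min(R,r/\nu)$. Choose $\wt w\simeq w$ with spectrum in $B(0,1)$, and put $F_i=|g_i|^2*\wt w_r$. Every $k$ in the spectrum of $F_i$ satisfies $|k\cdot N_i|\le\nu/r+20/R\le21/r'$. So $F_i$ is band-limited along $N_i$, and
$$\sup_{|t|\le C_hr'}F_i(y+tN_i)\les_h\frac1{r'}\int F_i(y+tN_i)\Big(1+\frac{|t|}{r'}\Big)^{-20d}dt .$$
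Apply the Loomis--Whitney inequality on a parallelepiped with edges parallel to the $N_i$ that contains $B(y,r')$. With $P_r=\prod_i(E_rg_i)^{2/n}$, this gives
$$\avg_{B(y,r')}P_r\le C_hP_{r'}(y),$$
where $C_h$ is independent of $\nu$. Hence $\int_{B(x,\rho)}P_r\le C_h\int_{B(x,\rho+r')}P_{r'}$ for every $\rho$. We pass from $r$ to $R$ in at most $1+\log R/\log(1/\nu)$ such steps, and the radii $r'$ add up to $O(R)$. The lemma follows from (E1).
\end{proof}

For curved families, the factor $R^\epsilon$ can be replaced by $\Lambda^\epsilon$ at larger exponents.

\begin{lem}\label{lem:ml2}
Let $q>2d/n$ and $\epsilon>0$, and let $\nu$ be small enough, depending on $q$, $\epsilon$ and $h$. Let $R=1/\delta$. If $v_1,\dots,v_d$ are transversal and $g_i$ is a $\Lambda$-curved, $(v_i,R)$-directed $\delta$-family, then
$$\avg_{B(x,R)}\prod_{i=1}^d(E_1g_i)^{q/d}\les_h\Lambda^\epsilon R^\beta\prod_{i=1}^dE_Rg_i(x)^{q/d}.$$
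\end{lem}
\begin{proof}
We adapt the argument of \cite{Tao}. Let $g$ be a $\Lambda$-curved $\delta$-family and let $1\le\rho\le R$. We first show that if $y_1,\dots,y_N\in B(x,R)$ are $\Lambda N^2\rho^{2d}$-separated, then
\begin{equation}\label{eq:sparse}
\sum_k\rho^nE_\rho g(y_k)^2\les R^nE_Rg(x)^2 .
\end{equation}
It suffices to treat one component, and by dilation we may take $s=1$. The convex function $\wt\phi$ is bounded above on $B(0,4)$ and is bounded below at a point of $B(0,1)$. So it is $O(1)$-Lipschitz on $B(0,3)$. Let
$$\mu(\xi,z)=R\,\chi_1(\xi)\,1_{|z-\wt\phi(\xi)|\le C\delta},$$
where $\chi_1\ge0$ is smooth, equals $1$ on $B(0,2)$, and is supported in $B(0,3)$. Then $\mu=R$ on the $\delta$-neighbourhood of the spectrum of $g$.

Van der Corput's lemma along lines gives $|\wh\mu(y)|\les(\Lambda/|y|)^{1/2}$ for $|y|\geq1$. Here we use the second derivative test if $|y|\les|y_d|$, and the first derivative test for a monotone derivative otherwise.

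Let $F_k$ be supported in $B(y_k,\rho)$. Plancherel's theorem in $\xi$ and the Cauchy--Schwarz inequality in the last variable give $\int|\wh F_k|^2\mu\les\rho\|F_k\|_2^2$. The cross terms are controlled by the decay of $\wh\mu$, so
$$\int\Big|\sum_k\wh F_k\Big|^2\mu\les\rho\sum_k\|F_k\|_2^2 .$$
Now multiply $g$ by a Schwartz function that has spectrum in $B(0,\delta)$ and modulus at least $1$ on $B(x,CR)$. Duality gives
$$\rho^{-1}\sum_k\int_{B(y_k+y,\rho)}|g|^2\les R^nE_Rg(x)^2,\qquad|y|\le R.$$
Averaging in $y$ bounds the part of \eqref{eq:sparse} that comes from $w_\rho1_{B(0,R)}$. Outside $B(0,R)$ we have $w_\rho\les(\rho/R)^{9d}w_R$, and $N\les(R/\rho)^d$. This proves \eqref{eq:sparse}.

Normalize so that $R^nE_Rg_i(x)^2=1$. By (E3) and (E1), $E_1g_i\les1$ on $B(x,2R)$. Let $Y$ be the set of lattice points in $B(x,R)$ at which $\prod_i(E_1g_i)^{1/d}\ge\alpha$, and let $N=\#Y$.

Fix a large integer $J$, and put $\rho_0=1$ and $\rho_{j+1}=C\Lambda N^2\rho_j^{2d}$. Let $Y_j$ be the set of $y\in Y$ for which $j$ is the least index with $\#(Y\cap B(y,\rho_{j+1}))\le N^{(j+1)/J}$. Then $Y=\bigcup_{j<J}Y_j$, and $\#(Y\cap B(y,\rho_j))\ge N^{j/J}$ for $y\in Y_j$. Take a maximal $3\rho_j$-separated subset of $Y_j$. Each of its points has at most $N^{1/J}$ of its points within distance $\rho_{j+1}/2$. So it splits into $O(N^{1/J})$ classes that are $\rho_{j+1}/2$-separated.

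Let $\{y_k\}$ be one such class and let $\rho=4\rho_j$. If $\rho\le R$, then Lemma \ref{lem:ml} with a small exponent $\epsilon_1$, H\"older's inequality and \eqref{eq:sparse} give
$$\sum_k\int_{B(y_k,\rho)}\prod_i(E_1g_i)^{2/n}\les_h\rho^{\epsilon_1}\sum_k\prod_i\big(\rho^nE_\rho g_i(y_k)^2\big)^{1/n}\les\rho^{\epsilon_1}.$$
If $\rho>R$, Lemma \ref{lem:ml} gives the same bound for the integral over all of $B(x,2R)$. Therefore
$$N\alpha^{2d/n}\les_hJN^{1/J}(C\Lambda N)^{C^J\epsilon_1}.$$
Choose $J$ large and then $\epsilon_1$ small. We get $N\les_h\Lambda^\epsilon\alpha^{-q_1}$ for some $q_1<q$. Summing over dyadic $\alpha\les1$ shows that $\int_{B(x,R)}\prod_i(E_1g_i)^{q/d}\les_h\Lambda^\epsilon$. This is the assertion, because $\beta=nq/2-d$.
\end{proof}

\subsection{The narrow part}
\begin{lem}\label{lem:narrow}
Let $e$ be a unit vector and let $\mu_0\in\R$. Let $\cT$ be a set of caps $\theta\in\Theta_h$ that meet $B(0,1)$. Assume that for each $\theta\in\cT$ there are $\xi\in\xi_\theta+\frac12W_\theta$ and $v\in\partial\phi(\xi)$ with $|v\cdot e-\mu_0|\le h$. Let $F_\theta$ be $\ell^2$-valued, with spectrum in $\{\xi\in2\theta,\ |z-\phi(\xi)|\le2h\}$. Then, for $2\le q<\infty$,
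$$\Big\|\sum_{\theta\in\cT}F_\theta\Big\|_q^q\les h^{-\gamma_{n-1}(q)-\epsilon}\sum_{\theta\in\cT}\|F_\theta\|_q^q .$$
\end{lem}
\begin{proof}
By Khintchine's inequality we may assume that the $F_\theta$ are scalar. We may also assume $e=e_n$ and $h\le1/40$. Write $\xi=(\xi',t)$ and $I=[-3,3]$. For $\theta\in\cT$ let
$$l=\max\{t:te_n\in W_\theta\}\in[h/2,1].$$
By Lemma \ref{lem:W}(iii), $|v_\theta\cdot e_n-\mu_0|\le3h/l$.

\emph{Step 1: choice of a slope.} We attach to $\theta$ a number $\mu$, and we put
$$k(t)=\phi(\xi_\theta+te_n)-\phi(\xi_\theta)-\mu t .$$
If $l=1$, take $\mu=\mu_0$. Then $k(t)\ge-3h|t|$ for all $t$.

If $l<1$, then $\Delta_{le_n}\phi(\xi_\theta)=h$. So the slopes of the two chords from $\xi_\theta$ to $\xi_\theta\pm le_n$ bound an interval of length $h/l$, which contains $v_\theta\cdot e_n$. Choose $\mu\in\mu_0+2^{-j}\Z$ in the middle third of this interval, where $2^{-j}\le h/(3l)<2^{1-j}$. Then $k(\pm l)\ge h/3$, and so $k(t)\ge h|t|/(3l)$ for $|t|\ge l$. Also $|\mu-\mu_0|\le24\cdot2^{-j}$.

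In both cases $|k(t)|\le4h$ for $|t|\le l$. Only $O(\log(1/h))$ values of $\mu$ occur. We may therefore assume that $\mu$ is the same for all $\theta\in\cT$.

\emph{Step 2: projection.} Define
$$\Phi(\xi')=\min_{t\in I}\big(\phi(\xi',t)-\mu t\big),\qquad G(\xi)=\phi(\xi)-\mu t-\Phi(\xi').$$
Then $\Phi\in\cC_{n-1}$, and $G\ge0$ on $\R^{n-1}\times I$. By Step 1, $G(\xi_\theta)\le15h$. Moreover, for points $\xi_\theta+te_n\in\R^{n-1}\times I$,
\begin{equation}\label{eq:fibre}
G(\xi_\theta+te_n)\le19h\ \text{ if }|t|\le l,\qquad\quad
G(\xi_\theta+te_n)>80h\ \text{ if }|t|>240\,l .
\end{equation}
For $\eta\in W_\theta$ we have
$$G(\xi_\theta+\eta)+G(\xi_\theta-\eta)+\Delta_{\eta'}\Phi(\xi'_\theta)=\Delta_\eta\phi(\xi_\theta)+2G(\xi_\theta)\le31h,$$
and the three terms on the left are nonnegative. Put $h'=40h$. It follows that the projection of $W_\theta$ to $\R^{n-1}$ lies in $W^\Phi_{h'}(\xi_\theta')$. It also follows that $F_\theta$ has spectrum in $\{|z-\mu t-\Phi(\xi')|\le h'\}$.

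Apply Lemma \ref{lem:dec} for $\Phi$ on the hyperplanes $x_n+\mu x_d=\text{const}$, and integrate. This gives
$$\Big\|\sum_\theta F_\theta\Big\|_q^q\les h^{-\gamma_{n-1}(q)-\epsilon}\sum_\omega\Big\|\psi_\omega(D')\sum_\theta F_\theta\Big\|_q^q,$$
where $\omega$ runs over the caps of $\Phi$ of depth $h'$. By \eqref{eq:analysis}, it remains to show that each $\omega$ meets the projection of $2\theta$ for only $O(1)$ caps $\theta\in\cT$.

\emph{Step 3: the caps above $\omega$.} For such a cap $\theta$, Lemma \ref{lem:W}(iv) gives $\xi_\theta'\in\xi_\omega+\frac12W_\omega$. Let
$$H(\xi)=\phi(\xi)-\mu t-\ell_\omega(\xi'),\qquad Z=\{\xi\in(\xi_\omega+W_\omega)\times I:H(\xi)\le2h'\}.$$
The function $H$ is convex, and $G\le H\le G+h'$ on $(\xi_\omega+W_\omega)\times I$. So $Z$ is convex and projects onto $\xi_\omega+W_\omega$. By \eqref{eq:fibre}, the fibre of $Z$ through $\xi_\theta$ contains $\xi_\theta\pm le_n$ and lies within distance $240\,l$ of $\xi_\theta$.

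Move the origin to $\xi_\theta$, and let $y\in Z$. There is $y_1\in Z$ with $y_1'=-y'/3$. The point $y_2=(y+3y_1)/4$ lies in the fibre through $0$, so $-cy_2\in Z$ with $c=1/240$. Then $-\frac c{4+3c}y$ is a convex combination of $-cy_2$ and $y_1$, so it lies in $Z$.

Since $0\le H\le2h'$ on $Z$, we get $\Delta_\eta\phi(\xi_\theta)\le4h'$ for $\eta\in\frac c{4+3c}(Z-\xi_\theta)$. Hence $W_\theta\supset c'(Z-Z)$ for some $c'\ges1$. As $\xi_\theta\in Z$, the packing principle finishes the proof.
\end{proof}

\subsection{Reduction to the multilinear estimates}
Tile $\R^n$ by cubes $\sigma$ of diameter $\nu$, with centers $v_\sigma$. For a $\delta$-family $u$ put
$$u^\sigma=\sum_{\omega\in\Theta_\delta:\ v_\omega\in\sigma}u_\omega .$$
By \eqref{eq:dir}, $u^\sigma$ is $(v_\sigma,1/\delta)$-directed. By (E2), $E_{1/\delta}u^\sigma\les E_{1/\delta}u$.

\begin{lem}\label{lem:bn}
Let $\delta\le h$, $S\subset[1,1+c_0h/100]$ and $2\le q<\infty$. Then
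$$\|u\|_q^q\le C_\epsilon h^{-\gamma_{n-1}(q)-\epsilon}\sum_{\theta\in\Theta_h}\|u_\theta\|_q^q+C_{h,\nu}\max\int\prod_{i=1}^d(E_1u^{\sigma_i})^{q/d}.$$
The maximum is over the $d$-tuples of cubes with transversal centers.
\end{lem}
\begin{proof}
Tile $\R^d$ by cubes $B$ of side $1/h$. We have $u=\sum_{\theta,\sigma}(u^\sigma)_\theta$, with $N=O_{h,\nu}(1)$ terms. Fix $B$ with $\|u\|_{L^q(B)}>0$. Call the pair $(\theta,\sigma)$ significant if
$$\|(u^\sigma)_\theta\|_{L^q(B)}\ge(2N)^{-1}\|u\|_{L^q(B)}.$$

Suppose first that no affine hyperplane in $\R^n$ is within distance $h/2$ of all the significant centers $v_\sigma$. A greedy choice then gives $d$ significant pairs with transversal centers. By (E1)--(E3), $\sup_B|(u^\sigma)_\theta|\les_h\inf_BE_1u^\sigma$. Hence
$$\int_B|u|^q\le C_{h,\nu}\int_B\prod_i(E_1u^{\sigma_i})^{q/d}.$$

Otherwise, let $\cT$ be the set of caps that occur in significant pairs. By \eqref{eq:nest}, $\cT$ satisfies the hypothesis of Lemma \ref{lem:narrow}. Also $\|u\|_{L^q(B)}\le2\|\sum_{\theta\in\cT}u_\theta\|_{L^q(B)}$. Choose Schwartz functions $\varphi_B$ with spectrum in $B(0,c_0h/10)$ such that $|\varphi_B|\ge1$ on $B$ and $\sum_B|\varphi_B|^q\les1$. Since $\phi(0)=0$ and $s-1\le c_0h/100$, every component of $\varphi_Bu_\theta$ has spectrum in $\{\xi\in2\theta,\ |z-\phi|\le2h\}$. Apply Lemma \ref{lem:narrow} to the functions $\varphi_Bu_\theta$.

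Summing over $B$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
We may assume $\epsilon\le\varsigma$. Let $h$ be a small dyadic number, to be fixed below, and let $c=c_0h/100$. The terms of depth $1$ in $[u]$ show that $\|E_{1/\delta}u\|_q^q\les[u]$. If $\delta\ge h$, the proposition therefore follows from (E3) and (E1).

Let $\delta<h$. Assume the proposition at depth $\delta/h$, with constant $K$, for all $\phi$ and all $\Lambda$. Apply Lemma \ref{lem:bn} with $\varsigma$ in place of $\epsilon$. By Section \ref{sec:resc}, its first term is at most
$$Ch^{-\gamma_{n-1}(q)-\varsigma}\,K(\Lambda/h)^\epsilon(\delta/h)^{-\beta}\,h^{-\varsigma}[u]\le Ch^\varsigma K\Lambda^\epsilon\delta^{-\beta}[u].$$
Here $C$ depends only on $d$ and $q$. Fix $h$ so that $Ch^\varsigma\le1/2$.

Since $q>2(d+2)/d\ge2d/n$, we can next choose $\nu$ as in Lemma \ref{lem:ml2}. Integrating that lemma in $x$, we bound the second term by
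$$C'\Lambda^\epsilon\delta^{-\beta}\|E_{1/\delta}u\|_q^q\le C''\Lambda^\epsilon\delta^{-\beta}[u].$$
The induction closes if $K\ge2C''$.
\end{proof}

\section{Proof of Lemma \ref{lem:dec}}\label{sec:dec}
We argue by induction on $n$, so the results of Section \ref{sec:model} are available.

\subsection{Counting caps}
Let $\Psi$ be a convex function on $\R^n$ with $\Psi(\xi)/|\xi|\to\infty$, and let $\Psi^*$ be its Legendre transform. Put
$$V(\xi)=\{\eta:\Delta_\eta\Psi(\xi)\le h\},\qquad
\partial_h\Psi(\xi)=\{v:\Psi(\xi)+\Psi^*(v)-v\cdot\xi\le h\}.$$
Thus $v\in\partial_h\Psi(\xi)$ if and only if $\Psi(\xi+\eta)\ge\Psi(\xi)+v\cdot\eta-h$ for all $\eta$.

\begin{lem}\label{lem:phase}
For every compact set $X$,
$$\int_X\frac{d\xi}{|V(\xi)|^2}\les h^{-n}\Big|\bigcup_{\xi\in X}\partial_h\Psi(\xi)\Big| .$$
\end{lem}
\begin{proof}
Fix $\xi$, and write $V=V(\xi)$ and $P=\partial_h\Psi(\xi)$. Take $v_1\in\partial\Psi(\xi)$ and let
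$$\Sigma=\{\eta:\Psi(\xi+\eta)-\Psi(\xi)-v_1\cdot\eta\le h\}.$$
By convexity, $v_1+h\Sigma^\circ\subset P$ and $\Sigma\cap(-\Sigma)\subset2V$. Taking polars gives $\frac h2V^\circ\subset P-P$. By John's theorem, $P$ contains a set $v_0+2chV^\circ$, where $c=1/(8n)$. The smaller set $P_0=v_0+chV^\circ$ has measure $\ges h^n/|V|$.

For $v\in\R^n$ let $P^*(v)=\{\xi':v\in\partial_h\Psi(\xi')\}$. This set has positive finite measure. Suppose that $v\in P_0$, $\xi'\in P^*(v)$ and $y\in chV^\circ$. Then $v+y\in P$, so
$$\Psi(\xi')\ge\Psi(\xi)+(v+y)\cdot(\xi'-\xi)-h,\qquad\Psi(\xi)\ge\Psi(\xi')+v\cdot(\xi-\xi')-h .$$
Adding these gives $y\cdot(\xi'-\xi)\le2h$. Hence $P^*(v)\subset\xi+(2/c)V$, and
$$\frac1{|V|^2}\les h^{-n}\int_{P_0}\frac{dv}{|V|}\les h^{-n}\int_{\partial_h\Psi(\xi)}\frac{dv}{|P^*(v)|}.$$
Integrate over $X$ and use Fubini's theorem.
\end{proof}

\begin{lem}\label{lem:count}
Tile $\R^n$ by cubes $Q$ of side $h^{1/2}$. Let $N_Q$ be the number of caps $\theta\in\Theta_h$ such that $\theta$ meets $B(0,1)$ and $2\theta$ meets $3Q$. Then
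$$\sum_QN_Q^2\les h^{-n/2}.$$
In particular, $O(h^{-n/2})$ caps meet $B(0,1)$.
\end{lem}
\begin{proof}
Take $\Psi=\phi+|\xi|^2$. Then $V(\xi)\subset W_h(\xi)\cap B(0,h^{1/2})$. For a cap counted by $N_Q$, pick $\xi^*\in2\theta\cap3Q$ and put
$$Y_\theta=\xi^*+c_0\big(W_\theta\cap B(0,h^{1/2})\big)\subset3\theta\cap5Q .$$
These sets have bounded overlap, and $|V(\xi)|\les|Y_\theta|$ for $\xi\in Y_\theta$. Therefore
$$N_Q^2\les\Big(\int_{5Q}\frac{d\xi}{|V(\xi)|}\Big)^2\les h^{n/2}\int_{5Q}\frac{d\xi}{|V(\xi)|^2}.$$
Sum over $Q$ and apply Lemma \ref{lem:phase} to a ball $X$ of radius $O(1)$. The sets $\partial_h\Psi(\xi)$, $\xi\in X$, lie in a ball of radius $O(1)$.
\end{proof}

For $\tau\in\Theta_h$, let $P_\tau$ be a smooth multiplier operator adapted to the box $\Pi_\tau$, with the following properties. Its symbol equals $1$ on $\{\xi\in\tau,\ |z-\phi|\le h\}$ and is supported in $\{\xi\in2\tau,\ |z-\phi|\le4h\}$. Its kernel has $L^1$ norm $O(1)$, and the derivatives of order $k$ of its symbol are $O(h^{-k})$.

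We now make two reductions. First, we may take $K=1$ in Lemma \ref{lem:dec}. This follows from a partition of unity and a translation in $\xi$, because each cap of depth $K\delta$ meets $O_K(1)$ caps of depth $\delta$, and conversely.

Second, it suffices to treat $q=2+4/n$, where $\gamma_n(q)=1$. Indeed, consider the map $(F_\tau)\mapsto\sum_\tau P_\tau F_\tau$ from $\ell^q(L^q)$ to $L^q$, the sum being over the caps of depth $\delta$ that meet $B(0,1)$. Its norm is $O(1)$ for $q=2$, and $O(\delta^{-n/2})$ for $q=\infty$ by Lemma \ref{lem:count}. At $q=2+4/n$ the lemma for that exponent bounds its norm by $O(\delta^{-1/q-\epsilon})$. Interpolation gives all the other exponents.

From now on $q=2+4/n$. Let $\cD(\delta)$ be the least constant such that
$$\|f\|_q^q\le\cD(\delta)\sum_{\omega\in\Theta_\delta}\|f_\omega\|_q^q$$
for all $\phi\in\cC_n$, all choices of caps, and all $f$ with spectrum in $\cN_\delta$. Trivially $\cD(\delta)\les\delta^{-nq}$. By \eqref{eq:resc},
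\begin{equation}\label{eq:resc2}
\sum_{\tau\in\Theta_h}\|f_\tau\|_q^q\les\cD(\delta/h)\sum_{\omega\in\Theta_\delta}\|f_\omega\|_q^q,\qquad\delta\le h .
\end{equation}
The argument of Section \ref{sec:resc} gives this for all $h$, dyadic or not.

\subsection{From the scale $r$ to the scale $r^2$}
Let $f$ have spectrum in $\cN_\delta$, with $\sum_{\omega\in\Theta_\delta}\|f_\omega\|_q^q=1$. Let $g_i=f^{\sigma_i}$, where the cubes $\sigma_1,\dots,\sigma_d$ have transversal centers. Put
$$\cA(r)=\int\prod_{i=1}^d(E_rg_i)^{q/d}.$$

\begin{lem}\label{lem:step}
Let $\epsilon$ and $\nu$ be as in Lemma \ref{lem:ml}. If $1\le r\le\delta^{-1/2}$ and $R=r^2$, then
$$\cA(r)\les_hR^\epsilon\cA(R)^{1/2}\big(R\,\cD(R\delta)\big)^{1/2}.$$
\end{lem}
\begin{proof}
Let $g=g_i$, and let $\tau$ run over the caps in $\Theta_{1/R}$ with $g_\tau\ne0$. Since $g_\tau=P_\tau g_\tau$, we can write
$$g=\sum_{k\in\Z}g^k,\qquad g^k=\sum_\tau P_\tau\big(g_\tau1_{2^k\le|g_\tau|<2^{k+1}}\big).$$
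By \eqref{eq:dir}, each $g^k$ is $(v_{\sigma_i},R)$-directed.

Let $\{\chi_Q\}$ be a smooth partition of unity adapted to the cubes $Q\subset\R^n$ of side $1/r$, with $\chi_Q$ supported in $2Q$. Then $\|\chi_Q(D)g^k\|_\infty\les2^kN_Q$. By (E2) and Lemma \ref{lem:count},
$$\sup(E_rg^k)^2\les4^k\sum_QN_Q^2\les4^kR^{n/2}.$$
Put $\mathsf e=(E_Rg)^2$ and $\mathsf d=\sum_\tau|g_\tau|^q*w_R$. Both parts of (E2), at scale $R$, give
$$(E_Rg^k)^2\les\sum_\tau\big(|g_\tau|^21_{|g_\tau|\ge2^k}\big)*w_R\les\min\big(\mathsf e,\,2^{-4k/n}\mathsf d\big).$$
We have $q=2d/n+2/n$. So the last two displays and Lemma \ref{lem:ml} imply
$$\avg_{B(x,R)}\prod_i(E_rg_i^{k_i})^{q/d}\les_hR^\epsilon\prod_iX_{i,k_i}(x)^{1/d},$$
where
$$X_{i,k}=R^{1/2}\,2^{2k/n}\min\big(\mathsf e_i,\,2^{-4k/n}\mathsf d_i\big)^{1+1/n}.$$
As a function of $k$, this is largest when $2^{4k/n}=\mathsf d_i/\mathsf e_i$. There it equals $(R\mathsf d_i)^{1/2}\mathsf e_i^{q/4}$, and it decays geometrically on both sides.

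We have $\prod_i(E_rg_i)^{1/d}\le\sum_{k_1,\dots,k_d}\prod_i(E_rg_i^{k_i})^{1/d}$. Minkowski's inequality therefore gives
$$\avg_{B(x,R)}\prod_i(E_rg_i)^{q/d}\les_hR^\epsilon\prod_i\Big((R\mathsf d_i(x))^{1/2}E_Rg_i(x)^{q/2}\Big)^{1/d}.$$
Integrate in $x$ and use H\"older's inequality. By \eqref{eq:resc2} applied to $g_i$, we have $\int\mathsf d_i\les\cD(R\delta)$. This proves the lemma.
\end{proof}

\subsection{The iteration}
Since $\gamma_{n-1}(q)=1-1/n$, Lemma \ref{lem:bn} and \eqref{eq:resc2} give
$$\|f\|_q^q\le Ch^{-1+1/(2n)}\cD(\delta/h)+C_{h,\nu}\max\cA(1),\qquad\delta\le h .$$
Fix $h$ so that $Ch^{1/(2n)}\le1/2$.

Let $\vartheta$ be the infimum of the numbers $\vartheta'\ge0$ for which $\cD(\delta)\les\delta^{-1-\vartheta'}$. We must show that $\vartheta=0$, so suppose that $\vartheta>0$. Choose an integer $J$ with $J\vartheta\ge2dq+3$. Put $\vartheta'=\vartheta+2^{-J}$ and $\epsilon=2^{-J-1}$, and take $\nu$ as in Lemma \ref{lem:ml}. For $0\le j\le J$ let
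$$r_j=\delta^{-2^{j-J}},\qquad\alpha_j=\delta^{1+\vartheta'}\cA(r_j).$$
Lemma \ref{lem:step} says that $\alpha_j\les\delta^{-\epsilon}\alpha_{j+1}^{1/2}r_j^{-\vartheta'}$. Since $r_j^{2^{-j}}=r_0$, it follows that
$$\alpha_0\les\delta^{-2\epsilon}\alpha_J^{2^{-J}}r_0^{-J\vartheta'}.$$
We have the trivial bound $\alpha_J\les\delta^{-nq}$, and (E1) gives $\cA(1)\le r_0^{dq/2}\cA(r_0)$. Hence
$$\cA(1)\les\delta^{-1-\vartheta'-2\epsilon}r_0^{2dq-J\vartheta}\le\delta^{-1-\vartheta_1},\qquad\vartheta_1=\vartheta-2^{-J}>0 .$$
Consequently
$$\delta^{1+\vartheta_1}\cD(\delta)\le\tfrac12(\delta/h)^{1+\vartheta_1}\cD(\delta/h)+C'.$$
Iterating gives $\cD(\delta)\les\delta^{-1-\vartheta_1}$, which contradicts the definition of $\vartheta$. This proves Lemma \ref{lem:dec}, and with it Proposition \ref{prop:model}. \qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}
In this section $2<q<\infty$, $\kappa=\kappa(q)$, and $\frac1{d+2}<\kappa<\frac1{d-1}$.

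\subsection{A square function estimate}
\begin{prop}\label{prop:sq}
Let $b\in C_c^\infty(-1,1)$. If $\varrho>0$ is small and $S\subset[1/8,8]$ is $\varrho$-separated, then
$$\Big\|\Big(\sum_{s\in S}\Big|b\Big(\frac{a(D)-s}\varrho\Big)f\Big|^2\Big)^{1/2}\Big\|_q\les\varrho^{-\lambda(q)}\|f\|_q .$$
\end{prop}

We begin with some normalizations. After splitting $S$ into $O(1)$ parts and dilating, we may assume that $S\subset[1,1+c]$, where $c$ is a small constant. By a partition of unity, we may assume that the spectrum of $f$ lies in a small ball about a point $\zeta_0\in\partial\Omega$. Rotate so that $\zeta_0=(0,-|\zeta_0|)$.

Near $\zeta_0$, every $y\in\partial a(\zeta)$ satisfies $|y|\le A$ and $y\cdot\zeta=a(\zeta)$. So $a$ decreases in $z$ at a rate between $1/(2A)$ and $A$. Hence $\partial\Omega$ is locally the graph of a convex Lipschitz function $\phi$. After dilating $\xi$ and $z$ by suitable constants, we may assume that $\phi\in\cC_n$ and that
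\begin{equation}\label{eq:gauge}
|a(\xi,z)-1|\simeq|z-\phi(\xi)|\quad\text{for }|\xi|\le9,\ |z-\phi(\xi)|\le9 .
\end{equation}
We may also assume that the spectrum of $f$ lies in $B(\zeta_0,1/4)$ in the new coordinates.

Let $\delta=C\varrho$ be dyadic, where $C\simeq1$ is large. Let $\cT_0$ be the set of caps $\omega\in\Theta_\delta$ that meet $B(0,1/2)$. For $\omega\in\cT_0$, define
$$m_{\omega,s}(\zeta)=\psi_\omega(\xi/s)\,b\Big(\frac{a(\zeta)-s}\varrho\Big)$$
when $\zeta/s$ lies in the region of \eqref{eq:gauge}, and $m_{\omega,s}(\zeta)=0$ otherwise. This function is supported in $s\cN_{\delta/2}$. It suffices to show that the operator
\begin{equation}\label{eq:op}
f\mapsto\Big(\sum_{\omega\in\cT_0}m_{\omega,s}(D)f\Big)_{s\in S}
\end{equation}
has norm $O(\delta^{-\lambda(q)})$ from $L^q$ to $L^q(\ell^2)$.

\subsection{The norm $[u]$}
Let $\theta\in\Theta_h$ meet $B(0,1)$, where $h\ge\delta$. By \emph{$\theta$-coordinates} we mean linear coordinates in which $U_\theta^\circ=(\delta/h)\Pi_\theta$ is comparable to the unit ball.

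By \eqref{eq:gauge}, $|a-1|\les h$ on $\{\xi\in\xi_\theta+W_\theta,\ |z-\ell_\theta(\xi)|\le4h\}$. Since $a$ is convex and homogeneous, it follows that
\begin{equation}\label{eq:lip}
\begin{gathered}
a/\delta\ \text{ is $O(1)$-Lipschitz in $\theta$-coordinates}\\
\text{on }\ s\{\xi\in\xi_\theta+\tfrac23W_\theta,\ |z-\ell_\theta(\xi)|\le3h\}.
\end{gathered}
\end{equation}

Call $m=(m_s)_{s\in S}$ \emph{admissible} if $m_s$ is supported in $s\cN_\delta$ and the following holds for every such $\theta$. In $\theta$-coordinates, the function $\psi_\theta(\xi/s)m_s(\zeta)$ is $O(1)$ and $O(1)$-Lipschitz, and its Hessian is a measure of mass $O(1)$ on each unit cube.

Let $\cT\subset\cT_0$, and let $\varphi_\omega$ be probability measures supported in a small fixed multiple of $\Pi_\omega$. We claim that
\begin{equation}\label{eq:adm}
m_s=\sum_{\omega\in\cT}m_{\omega,s}*\varphi_\omega\quad\text{is admissible.}
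\end{equation}
The term with index $\omega$ is supported in $s\cN_\delta\cap\{\xi/s\in2\omega\}$. So for a given $\theta$ we need only consider those $\omega$ for which $2\omega$ meets $\theta$. For these, \eqref{eq:nest} and Lemma \ref{lem:W}(i) give $W_\omega\supset\frac{\delta}{9h}W_\theta$. Thus, in $\theta$-coordinates, $\psi_\omega$ has bounded derivatives, and each unit cube meets $O(1)$ of the supports for fixed $s$.

By \eqref{eq:nest} and \eqref{eq:lip}, $a/\delta$ is convex and $O(1)$-Lipschitz on a neighbourhood of the support of $m_{\omega,s}$ of fixed size. Hence its Hessian has mass $O(1)$ on unit cubes near that support. This gives the required bounds for $m_{\omega,s}$. They are preserved by convolution with $\varphi_\omega$, and \eqref{eq:adm} follows.

\begin{lem}\label{lem:env}
There is $c_q>0$ such that, if $m$ is admissible and $u=(m_s(D)f)_{s\in S}$, then
$$[u]^{1/q}\les\big(\sup_s\|m_s\|_\infty\big)^{c_q}\|f\|_q .$$
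\end{lem}
\begin{proof}
Put $\varepsilon=\sup_s\|m_s\|_\infty$. Because of the factor $h^\varsigma$ in $[u]$, it suffices to estimate $\sum_{\theta\in\Theta_h}\|u_\theta\|_{q,U_\theta}^q$ uniformly in $h$.

Work in $\theta$-coordinates, and let $\mu_{\theta,s}=\psi_\theta(\xi/s)m_s$. Let $\varphi\ge0$ be an even bump function with integral $1$ and small support, and let $\varphi_j=2^{jd}\varphi(2^j\cdot)$. Write
$$\mu_{\theta,s}=\sum_{j\ge0}\mu^j_{\theta,s},\qquad\mu^0=\mu*\varphi,\qquad\mu^j=\mu*(\varphi_j-\varphi_{j-1}).$$
The moments of $\varphi_j-\varphi_{j-1}$ of order at most $1$ vanish. So for every multi-index $\iota$, the function $(2^{-j}\partial)^\iota\mu^j$ is $O(\min(\varepsilon,2^{-j}))$, and its $L^1$ norm on a unit cube is $O(4^{-j})$. Hence
\begin{equation}\label{eq:L2Q}
\|(2^{-j}\partial)^\iota\mu_{\theta,s}^j\|_{L^2(Q)}\les2^{-3j/2}\quad\text{for every unit cube $Q$.}
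\end{equation}
By \eqref{eq:lip}, on the support of $\mu^j_{\theta,s}$ we have $|a-s|\les\delta$ and $\xi/s\in2\theta$. So these supports have bounded overlap as $(\theta,s)$ varies. For fixed $\theta$, each unit cube meets $O(1)$ of them. Plancherel's theorem now gives
\begin{equation}\label{eq:two}
\sum_{\theta,s}\|\mu^j_{\theta,s}(D)f\|_2^2\les\min(\varepsilon,2^{-j})^2\|f\|_2^2 .
\end{equation}

Next we show that, in $\theta$-coordinates,
\begin{equation}\label{eq:infty}
\sup_x\sum_s\int_{B(x,1)}|\mu^j_{\theta,s}(D)f|^2\les2^{j(d-3)}\|f\|_\infty^2 .
\end{equation}
Take $x=0$ and write $f(y)=(1+4^{-j}|y|^2)^dg(y)$. Then $\|g\|_2^2\les2^{jd}\|f\|_\infty^2$. On the unit ball, $\mu^j(D)f$ is a finite combination, with bounded coefficients, of the functions $[(2^{-j}\partial)^\iota\mu^j](D)g$. For any multiplier $\mu$, local orthogonality gives
$$\int_{B(0,1)}|\mu(D)g|^2\les\sum_Q\Big(\int_Q|\mu\wh g|\Big)^2\le\sum_Q\|\mu\|_{L^2(Q)}^2\|\wh g\|_{L^2(Q)}^2,$$
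where the unit cubes $Q$ tile $\R^d$. Summing in $s$ and using \eqref{eq:L2Q}, we obtain \eqref{eq:infty}.

Interpolating between \eqref{eq:two} and \eqref{eq:infty} gives
$$\Big(\sum_\theta\big\|(\mu^j_{\theta,s}(D)f)_s\big\|_{q,U_\theta}^q\Big)^{1/q}\les\min(\varepsilon,2^{-j})^{1-2\kappa}\,2^{j(d-3)\kappa}\|f\|_q .$$
For small $c_q$ the right-hand side is at most $\varepsilon^{c_q}2^{-j(1-(d-1)\kappa-c_q)}\|f\|_q$. This is summable in $j$, because $(d-1)\kappa<1$.
\end{proof}

This lemma is the only place where the upper bound on $\kappa$ is used.

\subsection{Sorting the caps by curvature}
\begin{lem}\label{lem:flat}
There is a partition of $\cT_0$ into sets $\cT_\Lambda$, $\Lambda=1,2,4,\dots$, with
$$\#\cT_\Lambda\les\Lambda^{-1/2}\delta^{-n/2},$$
which has the following property. If $u$ is a $\delta$-family and $\xi/s\in\bigcup_{\omega\in\cT_\Lambda}2\omega$ on the spectrum of each $u_s$, then $u$ is $\Lambda$-curved.
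\end{lem}
\begin{proof}
Assume $\phi(0)=0$ and let $\Psi=\phi+(|\xi|-5)_+^2$. Call $v$ \emph{$\Lambda$-good} if there is a point $\xi_v$ such that
$$\Psi(\xi)\ge p_v(\xi):=v\cdot\xi-\Psi^*(v)+|\xi-\xi_v|^2/\Lambda\quad\text{for all }\xi .$$
We claim that the points of a fixed ball $B(0,C)$ which are not $\Lambda$-good have measure $O(1/\Lambda)$.

Suppose that $\Psi^*$ is differentiable at $v\in B(0,C)$. Let $\xi_v=\nabla\Psi^*(v)$ and
$$k(y)=\Psi^*(v+y)-\Psi^*(v)-\xi_v\cdot y .$$
If $k(y)\le\Lambda|y|^2/4$ for all $y$, then taking Legendre transforms shows that $v$ is $\Lambda$-good. For $|y|\ge1$ we have $k(y)\les|y|^2$, since $|\Psi^*|\les1+|\cdot|^2$. For $|y|=r\le1$, convexity and the formula for spherical means give
$$k(y)\les\avg_{B(0,2r)}k\les r^2\sup_{0<t\le2}t^{-n}\mu(B(v,t)).$$
Here $\mu\ge0$ is the distributional Laplacian of $\Psi^*$, which has mass $O(1)$ on $B(0,C+2)$. The claim follows from the weak type $(1,1)$ maximal inequality.

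Call $\omega\in\cT_0$ \emph{$\Lambda$-regular} if $\partial_\delta\Psi(\xi)$ contains a $\Lambda$-good point for some $\xi\in\omega$. Let $X$ be the union of the caps that are not $\Lambda$-regular. With $h=\delta$, we have $V(\xi)\subset CW_\delta(\xi)$ on $X$. By the Cauchy--Schwarz inequality, Lemma \ref{lem:phase} and the claim, the number of these caps is
$$\les\int_X\frac{d\xi}{|V(\xi)|}\les\Big(\int_X\frac{d\xi}{|V(\xi)|^2}\Big)^{1/2}\les\Lambda^{-1/2}\delta^{-n/2}.$$
Let $\cT_\Lambda$ consist of the caps for which $\Lambda\ge1$ is the least power of $2$ such that they are $\Lambda$-regular. The bound for $\#\cT_\Lambda$ follows; for $\Lambda=1$ we use Lemma \ref{lem:count}.

For each $\omega\in\cT_\Lambda$ choose $\xi\in\omega$ and a $\Lambda$-good point $v\in\partial_\delta\Psi(\xi)$. Let $\wt\phi$ be the maximum of the corresponding functions $p_v$. Then $\wt\phi\le\phi$ on $B(0,4)$, and $\wt\phi-|\cdot|^2/\Lambda$ is convex. The function $\xi'\mapsto\Psi(\xi')+\Psi^*(v)-v\cdot\xi'$ is nonnegative, and it is at most $\delta$ at $\xi$. So it is at most $3\delta$ on $\xi+W_\delta(\xi)$, which contains $2\omega$. Hence $\phi-\wt\phi\le3\delta$ on $2\omega$.
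\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sq}]
Let $T_\Lambda$ be the operator \eqref{eq:op} with $\cT_\Lambda$ in place of $\cT_0$. Choose $J\ge0$ with $2^{Jd}\simeq\Lambda^{1/4}$. Write $T_\Lambda=T'+T''$, where $T'$ is obtained by replacing each $m_{\omega,s}$ by $m_{\omega,s}*\varphi_J$, the convolution being taken in $\omega$-coordinates.

By \eqref{eq:adm}, the multipliers of $T'$ and $T''$ are admissible. By Lemma \ref{lem:flat}, both operators produce $\Lambda$-curved $\delta$-families. The multiplier of $T''$ is $O(2^{-J})$. Proposition \ref{prop:model} and Lemma \ref{lem:env} therefore give
$$\|T''\|_{L^q\to L^q(\ell^2)}\les\Lambda^\epsilon2^{-c_qJ}\delta^{-\lambda(q)},\qquad
\|T'\|_{L^{q_1}\to L^{q_1}(\ell^2)}\les\Lambda^\epsilon\delta^{-\lambda(q_1)},$$
where we fix $q_1$ with $2(d+2)/d<q_1<q$.

In $\omega$-coordinates, $m_{\omega,s}$ is supported in a ball of radius $O(1)$, and it satisfies the bounds used to prove \eqref{eq:infty}. Summing \eqref{eq:infty} over $j\le J$ and using (E3), we get
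$$\big\|\big((m_{\omega,s}*\varphi_J)(D)f\big)_s\big\|_{L^\infty(\ell^2)}\les2^{Jd}\|f\|_\infty .$$
Hence
$$\|T'\|_{L^\infty\to L^\infty(\ell^2)}\les2^{Jd}\,\#\cT_\Lambda\les\Lambda^{-1/4}\delta^{-n/2}.$$
Note that $n/2=\lambda(\infty)$. Interpolate the two bounds for $T'$ and take $\epsilon$ small. We obtain $\|T_\Lambda\|_{L^q\to L^q(\ell^2)}\les\Lambda^{-c'}\delta^{-\lambda(q)}$ for some $c'>0$. It remains to sum over $\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Choose $b\in C_c^\infty(-1/2,1/2)$ with $\wh b(r)=1+O(|r|^d)$. Let $b_j=2^jb(2^j\cdot)$, and fix a large integer $j_0$. For $m$ supported in $[1/4,4]$ we have
$$m=b_{j_0}*(b_{j_0}*m)+\sum_{j>j_0}(b_j+b_{j-1})*\big((b_j-b_{j-1})*m\big).$$
The series converges uniformly for the functions considered here, since $d\kappa>1/2$. Put $\wt b_{j_0}=b_{j_0}$ and $\wt b_j=b_j+b_{j-1}$ for $j>j_0$, and define
$$G_jf=\Big(\int_{1/8}^8|\wt b_j(a(D)-s)f|^2\,ds\Big)^{1/2}.$$
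Split the integral into $2^{-j}$-separated sets. Proposition \ref{prop:sq} then gives
$$\|G_jf\|_q\les2^{j/2}2^{j\lambda(q)}\|f\|_q=2^{jd\kappa}\|f\|_q .$$
By the Cauchy--Schwarz inequality in $s$,
\begin{equation}\label{eq:pointwise}
|T_mf|\les\sum_{j\ge j_0}\varepsilon_j(m)\,G_jf,
\end{equation}
where $\varepsilon_{j_0}(m)=\|m\|_2$ and $\varepsilon_j(m)=\|\min(1,2^{-j}|\cdot|)^d\,\wh m\|_2$ for $j>j_0$. We have $\|(2^{jd\kappa}\varepsilon_j(m))_j\|_{\ell^r}\les\|m\|_{B^{d\kappa}_{2,r}}$. Also $\varepsilon_j(m(\cdot/t))\les\varepsilon_j(m)$ for $1\le t\le2$.

Let $\cG_jf=\sup_{k\in\Z}G_{j,k}f$, where $G_{j,k}$ is defined like $G_j$ with $2^{-k}a$ in place of $a$. The function $G_{j,k}f$ depends only on a Littlewood--Paley piece $L_kf$, and $\sum_k\|L_kf\|_q^q\les\|f\|_q^q$. Hence $\|\cG_jf\|_q\les2^{jd\kappa}\|f\|_q$. If $m$ is supported in $[1/2,2]$, then \eqref{eq:pointwise} gives
$$M_mf\les\sum_j\varepsilon_j(m)\,\cG_jf .$$
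This proves the first estimate of the theorem.

For the second, assume $\|m\|_{B^{d\kappa}_{2,\infty}}=1$, and choose $q_1<q<q_2$ in the range of the theorem. The $j$-th term has norm $O(2^{jd(\kappa(q_i)-\kappa)})$ on $L^{q_i}$. We use Bourgain's summation argument \cite{Bo}. Let $f=1_E$ and $\alpha>0$, and split the sum where $2^{jd}=\alpha^q$. Apply Chebyshev's inequality in $L^{q_2}$ to the lower terms and in $L^{q_1}$ to the upper terms. This gives
$$|\{M_mf>\alpha\}|\les\alpha^{-q}|E|,$$
which is the restricted weak type bound. The statements for $T_m$ follow from $|T_mf|\le M_mf$ and duality. \qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Combining the dyadic pieces}
We use the following theorem of Carbery \cite{Car} and Seeger \cite{See}.

\begin{thmA}
Let $1<p_1<2$ and $\epsilon>0$. Suppose that the functions $\chi(|\zeta|)\mu(t\zeta)$, $t>0$, have $L^{p_1}$ multiplier norm and H\"older $C^\epsilon$ norm at most $K$. Then $\mu$ is an $L^p$ multiplier of norm $O(K)$ for $p_1<p<p_1'$.
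\end{thmA}

Let $p$ and $\alpha$ be as in Theorem \ref{thm:A}, and let $K=\sup_t\|\chi\,m(t\cdot)\|_{H^\alpha}$. Up to a constant, $K$ does not depend on the choice of $\chi$. Choose $p_1\in(1,2)$ with
$$\kappa(p)<\kappa(p_1)<\min\Big(\frac1{d-1},\frac\alpha d\Big).$$
Then $H^\alpha\subset B^{d\kappa(p_1)}_{2,1}$. By Theorem \ref{thm:B}, the functions $\chi(|\zeta|)m(ta(\zeta))$ are $L^{p_1}$ multipliers of norm $O(K)$. Since $\alpha>1/2$ and $a$ is Lipschitz, their $C^\epsilon$ norms are $O(K)$ for some $\epsilon>0$. Theorem A completes the proof. \qed

\subsection{Proof of Corollary \ref{cor}}
Near $t=1$, the function $(1-t)_+^\lambda$ belongs to $B^{\lambda+1/2}_{2,\infty}$. So (i) follows from Theorem \ref{thm:A}.

Let $\chi_0$ be smooth, equal to $1$ on $[0,1/4]$, and supported in $[0,1/2]$. Then
$$(1-t)_+^\lambda=\chi_0(t)+\sum_{k\ge0}m_k(2^kt),$$
where $m_k$ is supported in $[1/2,2]$ and $\|m_k\|_{B^{\lambda+1/2}_{2,\infty}}\les2^{-k}$. Theorem \ref{thm:B} applies to each $m_k$, and $T_{\chi_0}$ is bounded by Theorem \ref{thm:A}. This proves (ii).

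For (iii) it remains to bound $M_{\chi_0}$ on $L^p$. For $1\le t\le2$ write
$$\chi_0(a/t)=\big[\chi_0(a/t)-\chi_0(a)\big]+\big[\chi_0(a)-\chi_0(|\zeta|)\big]+\chi_0(|\zeta|),$$
and take the supremum over all dyadic dilates. The first term is controlled by \eqref{eq:pointwise} and the operators $\cG_j$. The second is an $L^p$ multiplier supported in an annulus, so its dilates can be summed in $\ell^p$. The third is controlled by the Hardy--Littlewood maximal function. Almost everywhere convergence follows by density. \qed

\subsection{The cylinder}\label{sec:cyl}
Let $\Omega=\{|\xi|\le1,\ |z|\le1\}$, so that $a=\max(|\xi|,|z|)$. Let $m$ be a nonzero function in $C_c^\infty(0,\infty)$, or let $m=(1-t)_+^\lambda$ with $\lambda>0$. Pick $r>0$ such that $m$ is smooth near $r$ and $m'(r)\ne0$.

Suppose that $T_m$ is bounded on $L^p$, where $p<2$. By de Leeuw's theorem \cite{dL}, the restriction $m(\max(|\xi|,r))$ to the hyperplane $z=r$ is a multiplier of $L^p(\R^n)$. Multiply it by a smooth radial cutoff that is supported near the sphere $|\xi|=r$ and equals $1$ close to it. The kernel of the product must lie in $L^p(\R^n)$.

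The radial profile of this product is continuous and piecewise smooth, and its derivative jumps at $r$. So the kernel equals
$$c\,|x|^{-(n+3)/2}\cos(r|x|+c')+O(|x|^{-(n+5)/2}),\qquad c\ne0 .$$
It lies in $L^p(\R^n)$ only if $p(n+3)>2n$, that is, only if $\kappa(p)<\frac3{2(d-1)}$. By duality the same condition is necessary for $p>2$. For $d\ge5$ this excludes an interval of exponents in $(1,2)$, however large $\lambda$ is.

\end{document}
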